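\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcounter{intro}
\renewcommand{\theintro}{\Alph{intro}}
\newtheorem{introthm}[intro]{Theorem}
\newtheorem{introcor}[intro]{Corollary}
\newtheorem{introdef}[intro]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{chunk}[theorem]{}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\height}{height}
\DeclareMathOperator{\dv}{div}
\newcommand{\V}{\mathrm{V}}
\newcommand{\m}{\mathfrak m}
\newcommand{\ma}{\mathfrak a}
\newcommand{\q}{\mathfrak q}
\newcommand{\QQ}{\mathbb Q}
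\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Kb}{\overline K}

\title{Lifting up to support over ramified regular local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{liftability, Serre liftability, ramified regular local rings, vanishing cycles, complex multiplication}

\begin{document}

\begin{abstract}
Let $R$ be a complete ramified regular local ring with residue field $\overline{\mathbb F}_p$ such that $R/pR$ has an isolated singularity. We construct a prime ideal $P$ in a power series ring over $R$ such that no finitely generated module with support $\V(P)$ lifts, or even Serre lifts, to an unramified regular local ring. Thus the weak form of Grothendieck's lifting problem, proposed by Hochster in 1975, fails for every such $R$ once variables are adjoined. The obstruction comes from vanishing cycles. An example shows that the hypothesis on $R/pR$ cannot be dropped.
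\end{abstract}
\maketitle

\section{Introduction}

Let $\varphi\colon Q\twoheadrightarrow R$ be a surjection of regular local rings; all modules are finitely generated. A $Q$-module $L$ is a \textit{lift} of $M=L\otimes_QR$ if $\Tor^Q_i(L,R)=0$ for $i>0$. It is a \textit{Serre lift} of $M$ if it satisfies the weaker condition
\[\dim L-\dim M=\dim Q-\dim R.\]
The second notion is due to KC and Soto Levins \cite{KS}, and it is studied further in \cite{KKMSW,ST}.

A regular local ring $(R,\m)$ of mixed characteristic $(0,p)$ is \textit{ramified} if $p\in\m^2$. If $R$ is also complete, then $R=Q/(f)$ with $Q$ an unramified regular local ring. Grothendieck asked whether every $R$-module lifts to $Q$. This would reduce Serre's conjectures on intersection multiplicities to the unramified case, which Serre had settled. Hochster \cite{Hochster} gave a counterexample, and he observed that much less is needed: it suffices to find, for each prime $P$ of $R$, \textit{some} liftable module with support $\V(P)$. Hochster's lifting problem, as recorded in \cite[Question 1.2]{Dao}, therefore has two parts. The first asks when $R/P$ lifts, and the second asks when some module with support $\V(P)$ lifts.

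Dao \cite[Section 4]{Dao} found a prime $P$ in a ramified regular local ring for which $R/P$ does not lift. His obstruction, like Hochster's, is infinitesimal and depends on the annihilator of the module. In the second part of the problem the annihilator is prescribed only up to radical, and we know of no earlier negative example over a ramified ring. Serre's positivity conjecture has recently been proved by other methods \cite{OpenAI,Ma,Lau}. This does not decide whether the lifts that Hochster asked for exist.

\subsection*{New results}
We show that they do not, and that the failure is caused by ramification itself. The second part of Hochster's problem concerns the following property; see Lemma~\ref{supports}.

\begin{introdef}
Let $Q$ be a regular local ring and $f$ a nonzero element of its maximal ideal. A prime $P$ of $R=Q/(f)$ \textit{lifts up to support} to $Q$ if there is a prime $\q$ of $Q$ with $f\notin\q$ and $\sqrt{\q R}=P$.
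\end{introdef}

\begin{introthm}\label{main}
Let $R$ be a complete ramified regular local ring with residue field $\overline{\mathbb F}_p$, and assume that $R/pR$ is regular on its punctured spectrum. Then there is a prime ideal $P$ in a power series ring $R'$ in finitely many variables over $R$ with the following property. If $Q'$ is any unramified regular local ring surjecting onto $R'$, then no $R'$-module with support $\V(P)$ lifts, or Serre lifts, to $Q'$.
\end{introthm}

The hypothesis on $R/pR$ holds for every ramified discrete valuation ring and for a general ramified ring of any dimension. It cannot be dropped; see Example~\ref{positive}. We obtain a complete answer for the rings that satisfy it, when variables may be adjoined.

\begin{introcor}\label{dichotomy}
Let $Q$ be a complete unramified regular local ring with residue field $\overline{\mathbb F}_p$. Let $R=Q/(f)$ be regular of mixed characteristic, with $f\neq0$ and with $R/pR$ regular on its punctured spectrum. The following are equivalent, where $x$ ranges over finite sets of variables.
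\begin{enumerate}
\item The ring $R$ is unramified.
\item Every $R[[x]]$-module lifts to $Q[[x]]$.
\item Every prime of $R[[x]]$ lifts up to support to $Q[[x]]$.
\end{enumerate}
\end{introcor}

The proof has two parts. Let $W$ be the ring of Witt vectors of $\overline{\mathbb F}_p$. Since $R$ is ramified, it has vanishing cycles over $W$. They show that the hypersurface $R\otimes_W\Lambda$ is not a rational homology manifold, where $\Lambda$ is either $\overline{\mathbb F}_p$ or a suitable finite extension of $W$. In Section~\ref{S_cone} we use this to build a cone $\Sigma$ that does not lift up to support \textit{as a $\Lambda$-scheme}. A lift over $W$ need not carry a $\Lambda$-structure. In Sections~\ref{S_framings} and~\ref{S_proof} we force one, by multiplying $\Sigma$ with the cone over a finite cover of an abelian scheme that has many endomorphisms. From any lift of the product we extract a lift of $\Sigma$ over $\Lambda$.

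Several ingredients have precedents. Topological obstructions to smoothing cones go back to Hartshorne \cite{Hartshorne}, and cones over abelian varieties were treated by Sommese \cite{Sommese}. Our use of a quaternion algebra is Serre's well-known argument about supersingular elliptic curves. Van Dobben de Bruyn \cite{vDdB} used maps to curves of higher genus to force line bundles to lift, and so constructed a surface that is not dominated by any smooth proper liftable variety. Section~\ref{S_framings} is a cohomological variant of his idea; see \cite{HZ} for another obstruction coming from the cohomology ring. In our setting the lift is local, its special fiber is not reduced, and its singularities are arbitrary.

\section{Lifting up to support}

In this section we reduce Theorem~\ref{main} to a statement about henselian rings.

\begin{chunk}
Set $k=\overline{\mathbb F}_p$, $W=W(k)$ and $K=W[1/p]$. Until Section~\ref{S_examples}, the ring $R$ is as in Theorem~\ref{main}, of dimension $d$. Thus $R=W[[y]]/(f)$, where $y=y_1,\dots,y_d$ maps to a regular system of parameters. A superscript $h$ denotes henselization at the origin, and $Y^\circ$ denotes the punctured spectrum of a local scheme $Y$.

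Fix a prime $\ell\neq p$. We write $H^j(-)$ for $\big(\varprojlim H^j_{\text{\'et}}(-,\mathbb Z/\ell^m)\big)\otimes\QQ$, and we trivialize Tate twists by a choice of roots of unity in $W$. We use proper base change, absolute purity, Gysin maps and duality freely; see \cite[XVI, XVII]{ILO}. By de Jong \cite[Theorems 4.1 and 6.5]{deJong}, every integral affine scheme of finite type over $W$ has a regular projective alteration. Hence so does every henselization of such a scheme that is integral.
\end{chunk}

\begin{lemma}\label{supports}
Let $R'=R[[x]]$, and let $Q'\twoheadrightarrow R'$ be a surjection from an unramified regular local ring. If a module with support $\V(P)$ lifts or Serre lifts to $Q'$, then $P$ lifts up to support to $W[[y,x]]$. Conversely, if $P$ lifts up to support to $W[[y,x]]$, then some module with support $\V(P)$ lifts to that ring.
\end{lemma}

\begin{proof}
The kernel of $Q'\to R'$ is generated by a regular sequence, so lifts are Serre lifts. We may complete $Q'$. Then $Q'=W[[y,x,t]]$, with the variables $t$ mapping to zero. If $L$ is a Serre lift, then $\dim L/tL\geq\dim R'/P+1$. Let $\q$ be a prime of maximal dimension in the support of $L/tL$. The set $\V(\q,f)$ lies in $\V(P)$ and has dimension at least $\dim R'/P$. Hence it equals $\V(P)$, and $f\notin\q$. For the converse, $W[[y,x]]/\q$ is a lift of $R'/\q R'$.
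\end{proof}

\begin{lemma}\label{polynomial}
One can choose $f$ to be a polynomial such that the closure $\mathcal X$ of $\V(f)$ in $\PP^d_W$ is smooth over $W$ away from the origin of its special fiber.
\end{lemma}

\begin{proof}
By the Jacobian criterion, the elements $\partial f/\partial y_i$ generate an $\m$-primary ideal of $R$. Let $f'\equiv f$ modulo a high power of $(y)$. By Tougeron's implicit function theorem \cite[Section 5]{Artin}, $f'$ has a zero in $R^d$ congruent to $y$ modulo $\m^2$. This gives a surjection $W[[y]]/(f')\to R$ of regular local rings of dimension $d$, which is an isomorphism. By Bertini's theorem, a general such polynomial $f'$ of large degree defines a hypersurface in $\PP^d_k$ that is smooth away from the origin. The nonsmooth locus of $\mathcal X\to\Spec W$ is proper and has the origin as an isolated point, so it consists of the origin alone.
\end{proof}

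We fix such an $f$, and we set $R^h=W[y]^h/(f)$.

\begin{lemma}\label{approximation}
Let $P^h$ be a prime of $W[y,x]^h/(f)$ whose extension $P$ to $R[[x]]$ is prime. If $P$ lifts up to support to $W[[y,x]]$, then $P^h$ lifts up to support to $W[y,x]^h$.
\end{lemma}

\begin{proof}
Regard $P^h$ as an ideal of $W[y,x]^h$, say of height $c+1$. Let $\q=(q_1,\dots,q_r)$ be a prime of height $c$ that lifts $P$. Choose a system of parameters of $W[[y,x]]$ whose first $c$ members $g=g_1,\dots,g_c$ lie in $\q$. Choose $t\notin(g)$ with $t\q\subseteq(g)$. For some $e$ we have
\[(g)\subseteq(q),\qquad t\,(q)\subseteq(g),\qquad (P^h)^e\subseteq(q,f).\]
These containments are expressed by finitely many equations. By Artin approximation \cite[Theorem 1.10]{Artin}, they have solutions $q',g',t'$ in $W[y,x]^h$ arbitrarily close to the given one. For a close enough solution, $g'$ is part of a system of parameters and $t'\notin(g')$. Then $(q')$ lies in an associated prime $\q'$ of $(g')$, which has height $c$. The ideal $\sqrt{\q'+(f)}$ contains $P^h$ and has height at most $c+1$, so it equals $P^h$.
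\end{proof}

\section{Vanishing cycles and an unliftable cone}\label{S_cone}

In this section we find a ring $\Lambda$ and a cone that does not lift over $\Lambda$. For a strictly henselian local scheme $Y$, call a class in $H^*(Y^\circ)$ \textit{constant} if it comes from $H^*(Y)=\QQ_\ell$.

\begin{lemma}\label{link}
There is a $W$-algebra $\Lambda$, equal either to $k$ or to the ring of integers of a finite extension of $K$, with the following properties. The scheme $Y=\Spec(R^h\otimes_W\Lambda)$ has dimension $\delta\geq1$, the scheme $Y^\circ$ is regular, and $H^j(Y^\circ)$ contains a nonconstant class for some $j<2\delta-1$.
\end{lemma}

\begin{proof}
For every $\Lambda$, regularity of $Y^\circ$ follows from Lemma~\ref{polynomial}. If $d=1$, take $\Lambda=R$; then $Y^\circ$ is disconnected. Assume that $d\geq2$.

Let $M^j=H^j(\Spec R^h\otimes_W\Kb)$ be the stalks of the nearby cycles at the origin. They vanish for $j\geq d$ by \cite[I, 4.2]{SGA7}, and
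\begin{equation}\label{euler}
\sum_j(-1)^j\dim M^j-1=\chi(\mathcal X_{\Kb})-\chi(\mathcal X_k).
\end{equation}
All smooth hypersurfaces of a given degree and dimension have the same Euler characteristic. So the right side of \eqref{euler} can also be computed from a general pencil over $k$ through $\mathcal X_k$. It equals $\pm\dim\Psi$, where $\Psi$ is the space of vanishing cycles of that pencil at the origin. Deligne's Milnor formula \cite[XVI, 2.4]{SGA7} says that $\dim\Psi$ plus the Swan conductor of $\Psi$ is the Milnor number. This number is positive because $R/pR$ is singular. Hence $\Psi\neq0$, and \eqref{euler} is nonzero.

By the local monodromy theorem, there is a finite extension $K_1$ of $K$ such that $I=\Gal(\Kb/K_1)$ acts unipotently on each $M^j$. Let $Y_1$ and $Y_k$ be the schemes $Y$ associated with the integers of $K_1$ and with $k$. Suppose that neither has the required class. Put $U=Y_1\setminus Y_k$. We have exact sequences
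\begin{gather*}
H^j(Y_1^\circ)\to H^j(U)\to H^{j-1}(Y_k^\circ),\\
0\to(M^{j-1})_I\to H^j(U)\to(M^j)^I\to0.
\end{gather*}
The first gives $\dim H^j(U)\leq1$ for $j=0,1$, and $H^j(U)=0$ for $2\leq j\leq d-1$. A unipotent permutation representation is trivial, so the second gives $M^0=\QQ_\ell$. It then gives $(M^j)^I=0$ for $1\leq j\leq d-1$. By unipotence these $M^j$ vanish, so \eqref{euler} is zero. This is a contradiction.
\end{proof}

Fix $\Lambda$, $Y$ and $\delta$ as in Lemma~\ref{link}.

\begin{lemma}\label{trace}
There exist a regular projective alteration $\rho\colon\Gamma\to Y$ of an irreducible component of $Y$ and a class $\beta\in H^*(\Gamma)$ whose Gysin image $\rho_*\beta\in H^*(Y^\circ)$ is not constant.
\end{lemma}

\begin{proof}
First let $\Gamma$ be a disjoint union of regular projective alterations of all the components, with closed fiber $\Gamma_0$. Suppose that $\rho_*\beta$ is constant for all $\beta$. Let $a\in H^j(Y^\circ)$ be nonconstant with $j<2\delta-1$. By duality, the pairing
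\[H^{2\delta-1-j}(\Gamma)\times H^{j+1}_{\Gamma_0}(\Gamma)\to\QQ_\ell\]
is perfect. By the projection formula, its value on $(\beta,\partial\rho^*a)$ is, up to sign, the trace of $\rho_*\beta\cup a$. This is zero, since $\rho_*\beta$ is a constant class of positive degree. So $\partial\rho^*a=0$, and $\rho^*a$ extends to $\Gamma$. Divide this extension, on each component of $\Gamma$, by the degree of that component. The resulting class has Gysin image $a$, a contradiction. Finally, pass to a suitable connected component of $\Gamma$.
\end{proof}

\begin{chunk}\label{cone}
Embed $\Gamma$ in $\PP^r_Y$, and put $N=(r+1)\delta$. Let $\mathcal E$ be the total space of the vector bundle $\mathcal O(-1)^{\oplus\delta}\subseteq\mathcal O_\Gamma^{\oplus N}$. Let $\Sigma$ be the image of the proper map
\[g\colon\mathcal E\to Y\times\mathbb A^N,\]
and let $x$ denote the coordinates on $\mathbb A^N$. Then $\Sigma$ is an integral cone of dimension $2\delta$. A matrix of rank one determines its image, so $g$ identifies $\mathcal E\setminus\Gamma$ with $\Sigma\setminus\V(x)$.

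We will use the following fact. A finitely generated $\mathbb N$-graded domain whose degree zero part is excellent, henselian and local is analytically irreducible at its homogeneous maximal ideal. Indeed, its normalization is graded with local degree zero part. In particular, $\Sigma^h$ is integral.
\end{chunk}

\begin{proposition}\label{obstruction}
The prime defining $\Sigma^h$ does not lift up to support to $\Lambda[y,x]^h$.
\end{proposition}

\begin{proof}
Let $\mathcal Y=(Y\times\mathbb A^N)^h$. This is the hypersurface $\V(f)$ in the regular scheme $\Spec\Lambda[y,x]^h$, and $Y=\V(x)\subseteq\mathcal Y$. Suppose that an integral closed subscheme $T$ of codimension $c=N-\delta$ meets $\mathcal Y$ exactly in $\Sigma^h$. The cycle class of $T$ restricts to a class
\[\kappa\in H^{2c}_{\Sigma^h}(\mathcal Y).\]
Over $Y^\circ$ the scheme $\mathcal Y$ is regular. There $\kappa$ is $\mu$ times the cycle class of $\Sigma^h$, where $\mu>0$ is the length of $\mathcal O_T/(f)$ at its generic point.

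Since $\dim\Gamma_0<\delta$, we have $H^{2\delta}(\mathcal E)=H^{2\delta}(\Gamma_0)=0$. So the Thom class in $H^{2\delta}_\Gamma(\mathcal E)$ is $\partial e$ for some $e\in H^{2\delta-1}(\mathcal E\setminus\Gamma)$. Given $\beta\in H^j(\Gamma)$, view $e\cup\beta$ as a class on $\Sigma^h\setminus Y$. Let $r(\beta)$ be its image under
\[H^{j+2\delta-1}(\Sigma^h\setminus Y)\xrightarrow{\ \cup\kappa\ }H^{j+2N-1}(\mathcal Y\setminus Y)\xrightarrow{\ \partial\ }H^{j+2N}_Y(\mathcal Y)\cong H^j(Y).\]
The last isomorphism is purity for the zero section of a smooth morphism.

Over $Y^\circ$, the first map is $\mu$ times the Gysin map $g_*$, and $\partial g_*(e\cup\beta)=g_*(\partial e\cup\beta)$. Now $\partial e\cup\beta$ is the Gysin image of $\beta$ under the zero section of $\mathcal E$, and $g$ restricts to $\rho$ on that section. Therefore $r(\beta)$ restricts to $\mu\rho_*\beta$ on $Y^\circ$. So $\rho_*\beta$ is constant for every $\beta$, contradicting Lemma~\ref{trace}.
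\end{proof}

\section{Framings}\label{S_framings}

In this section we construct a projective $\Lambda$-scheme $X$ whose cohomology detects the $\Lambda$-structure. Let $\Qb$ be the algebraic closure of $\QQ$ in $\Kb$. Fix an embedding $\Qb\subseteq\CC$ and an isomorphism $\Qb_\ell\cong\CC$. Every field of characteristic zero below has cardinality at most that of $\CC$. So if it contains $\Qb$, it embeds in $\CC$ over $\Qb$.

\begin{chunk}\label{abelian}
We first choose a $\Lambda$-algebra $\Lambda'$, an abelian scheme $A_0$ over $\Lambda'$, and an algebra $F\subseteq\operatorname{End}(A_0)\otimes\QQ$.

If $\Lambda=k$, let $\Lambda'=k$. Let $A_0$ be a supersingular elliptic curve, and let $F$ be its quaternion algebra of endomorphisms.

Otherwise, let $K_1\subseteq\Kb$ be the fraction field of $\Lambda$. Since $k=\overline{\mathbb F}_p$, Krasner's lemma and weak approximation give a totally real number field $F_0$ and an embedding $\tau_0\colon F_0\to\Kb$ with $K_1=K\cdot\tau_0(F_0)$. Let $F_1$ be an imaginary quadratic field in which $p$ splits. Its two embeddings in $\Kb$, written $+$ and $-$, have image in $K$. The field $F=F_0\otimes F_1$ has the CM type
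\[\Phi=\{(\tau_0,+)\}\cup\{(\tau,-):\tau\neq\tau_0\}.\]
Choose an abelian variety over $\Qb$ with complex multiplication of type $(F,\Phi)$. It has potentially good reduction \cite{SerreTate}. So it extends to an abelian scheme $A_0$ over the integers $\Lambda'$ of a finite extension of $K_1$. The fiber of $A_0$ along a $W$-embedding $\gamma\colon\Lambda'\to\Kb$ has CM type $\gamma\Phi$. This type determines $\gamma\tau_0$, so
\begin{equation}\label{reflex}
\text{the CM type of $A_0\otimes_\gamma\Kb$ determines $\gamma|_\Lambda$.}
\end{equation}

In both cases put $A=A_0\times A_0$, of relative dimension $n\geq2$. Put $H=H^1(A)$, so that $H^*(A)=\bigwedge^*H$. The matrix algebra $\mathrm M_2(F)$ acts on $H$. If $\Lambda=k$, then $H\otimes\Qb_\ell$ is a simple module. Otherwise, it is the direct sum of the eigenspaces $H_\tau$ for $\tau\colon F\to\Qb_\ell$, and these are pairwise nonisomorphic simple modules.

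Let $L_0$ be an ample line bundle on $A$ whose Rosati involution restricts to the conjugate transpose on $\mathrm M_2(F)$. Recall that $L\mapsto\phi_{L_0}^{-1}\phi_L$ identifies the rational N\'eron--Severi group of an abelian variety with the space of symmetric endomorphisms \cite[Section 20]{MumfordAV}. Hermitian matrices generate the algebra $\mathrm M_2(F)$. So, after enlarging $\Lambda'$, there are ample line bundles $L_0,\dots,L_b$ whose classes $\eta_i\in\bigwedge^2H$ have the following property:
\begin{equation}\label{generate}
\text{the endomorphisms $\eta_0^{-1}\eta_i$ of $H^\vee$ generate $\mathrm M_2(F)$.}
\end{equation}
\end{chunk}

\begin{chunk}\label{cover}
For each $i$, choose a finite morphism $A\to\PP^n_{\Lambda'}$ given by sections of a power of $L_i$. Choose a smooth projective curve $C$ of genus at least two over $\Lambda'$, with a finite map to $\PP^1$. It gives a finite flat map $C^n\to\operatorname{Sym}^n\PP^1=\PP^n$. Pull this map back along each of the maps $A\to\PP^n$, and form the fiber product of the results over $A$. Let $X$ be a reduced irreducible component of this product.

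Then $X\to A$ is finite and surjective. The image of each $\eta_i$ in $H^2(X)$ is a linear combination of classes pulled back from $H^2(C)$ along morphisms $X\to C$.

A \textit{framing} of a scheme $D$ is a linear map $h\colon H^1(X)\to H^1(D)$ with the following property: whenever $\sum a_i\cup b_i=0$ in $H^2(X)$, the class $\sum h(a_i)\cup h(b_i)$ is a $\QQ_\ell$-linear combination of first Chern classes of line bundles. Framings pull back to framings. We also write $h$ for the induced ring homomorphism $\bigwedge^*H\to H^*(D)$.
\end{chunk}

\begin{lemma}\label{hodge}
Let $D$ be a connected smooth projective variety over an algebraically closed field $\Omega\supseteq\Qb$. Let $h$ be a framing of $D$ with $h(\eta_0)^n\neq0$. Then $\Lambda\neq k$. Moreover, there exist an abelian variety $A'$ over $\Qb$, a morphism $u\colon D\to A'_\Omega$, and a linear map $h'\colon H\to H^1(A')$ such that $h|_H=u^*h'$ and each $h'(H_\tau)$ has Hodge type $(1,0)$ or $(0,1)$.
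\end{lemma}

\begin{proof}
Homomorphisms of abelian varieties do not change under extensions of algebraically closed fields. So we may assume that $\Omega=\CC$. Extend scalars along an \textit{arbitrary} isomorphism $\Qb_\ell\cong\CC$. Write $h(a)=\alpha(a)+\alpha'(a)$, where $\alpha(a)$ is a holomorphic $1$-form and $\alpha'(a)$ is an antiholomorphic one. Chern classes have type $(1,1)$. So $\sum a_i\cup b_i=0$ implies that the holomorphic form $\sum\alpha(a_i)\wedge\alpha(b_i)$ vanishes identically.

For a morphism $c\colon X\to C$, it follows that there is a $2$-form $\omega$ with
\[\alpha(c^*a)\wedge\alpha(c^*b)=\langle a,b\rangle\,\omega\qquad\text{for all }a,b\in H^1(C).\]
Evaluate this on a pair of tangent vectors. As an alternating form in $(a,b)$, the left side has rank at most two, while $\langle-,-\rangle$ has rank at least four. Hence $\omega=0$. By \ref{cover}, the form $(\bigwedge^2\alpha)(\eta_i)$ vanishes for every $i$. The same holds for $\alpha'$.

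For $t\in D$, let $I_t$ and $I'_t$ be the images of the maps $T^{1,0}_tD\to H_\CC^\vee$ and $T^{0,1}_tD\to H_\CC^\vee$ dual to $\alpha$ and $\alpha'$. We have shown that they are isotropic for every $\eta_i$. Since $h(\eta_0)^n\neq0$, we have $I_t+I'_t=H_\CC^\vee$ on a nonempty open set. There both spaces are Lagrangian for $\eta_0$, so they are stable under each $\eta_0^{-1}\eta_i$. By \eqref{generate}, they are complementary $\mathrm M_2(F)$-submodules of dimension $n$. This is impossible if $\Lambda=k$.

If $\Lambda\neq k$, there are only finitely many submodules. So $I_t$ and $I'_t$ are constant on a smaller open set. By the identity theorem, each $H_\tau$ is killed by $\alpha$ or by $\alpha'$. Thus $h(H_\tau)$ has type $(0,1)$ or $(1,0)$.

The isomorphism $\Qb_\ell\cong\CC$ was arbitrary. So every $\operatorname{Aut}(\CC)$-conjugate of every $h(H_\tau)$ in $H^1(D,\QQ)\otimes\CC$ has type $(0,1)$ or $(1,0)$. These conjugates span the complexification of a rational Hodge substructure $M$. The Hodge cocharacter of $M$ acts by scalars on each of them, and hence so do all of its $\operatorname{Aut}(\CC)$-conjugates. Therefore the Mumford--Tate group of $M$ is commutative. The corresponding quotient $A'$ of the Albanese variety of $D$ is then of CM type \cite{MumfordCM}, so it is defined over $\Qb$. Take $u$ to be the induced map.
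\end{proof}

\section{Lifting the vertex}\label{S_proof}

In this section we prove Theorem~\ref{main}.

\begin{chunk}\label{prime}
Let $L$ be the pullback to $X$ of a power of $L_0$, chosen so that
\[\mathcal A=\Lambda\oplus\bigoplus_{j\geq1}H^0(X,L^j)\]
is generated over $\Lambda$ by a finite set $w$ of elements of degree one. Rescale $\eta_0$ so that it maps to $c_1(L)$. Let $S$ be a reduced irreducible component of $\Sigma\times_\Lambda\Spec\mathcal A$. Put $s=\dim\Sigma$. Since $\mathcal A$ is flat over $\Lambda$, the scheme $S$ is a cone over $\Sigma$ of dimension $s+n+1$, with vertex $\V(w)=\Sigma$.

Write $\Lambda=W[\varpi]$, with $\varpi$ in the maximal ideal. Sending a new variable $z$ to $\varpi$ embeds $S$ in $\Spec R^h[x,z,w]$. By \ref{cone}, the scheme $S$ defines a prime ideal
\[P\subseteq R'=R[[x,z,w]].\]
\end{chunk}

\begin{chunk}\label{setup}
Suppose, for a contradiction, that $P$ does not have the property in Theorem~\ref{main}. By Lemmas~\ref{supports} and~\ref{approximation}, the ring $W[y,x,z,w]^h$ has a quotient domain $B_0$ of dimension $s+n+2$ in which $\V(f)=S^h$. Let $B$ be the normalization of $B_0$. The ideal $\ma=(f,w)B$ has height $n+2\geq4$. The reduced scheme $U_0=\V(f)\setminus\V(\ma)\subseteq\Spec B$ maps to $X$, and the pullback of $L$ to $U_0$ is trivial.

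Choose a regular projective alteration $\pi\colon Z\to\Spec B$. Let $E_1,E_2,\dots$ be the prime divisors of $Z$ whose images meet $\V(f)$ only inside $\V(\ma)$. These images have dimension at most $s+1$. So the $E_j$ are exceptional, and there are finitely many of them.

Let $Z^\flat\subseteq Z\times_WX$ be the closure of the graph of $\pi^{-1}(U_0)_{\mathrm{red}}\to X$. Let $v\colon Z^\flat\to X$ be the projection. Let $G_t$ be the components of the normalization of $Z^\flat$. They map birationally onto those components of $\dv(f)$ that are not among the $E_j$.
\end{chunk}

\begin{lemma}\label{extend}
There is a framing $h$ of $Z$ that agrees with $v^*$ on each $G_t$, such that
\[\theta\coloneqq h(\eta_0)=\sum_ja_j\,c_1(E_j)\qquad\text{for some }a_j\in\QQ_\ell.\]
\end{lemma}

\begin{proof}
The ring $B$ is excellent and henselian. So integral schemes proper over $B$ remain integral when $B$ is completed, and their cohomology does not change. We may therefore assume in this proof that $B$ is complete.

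By Theorem~\ref{lefschetz}, the scheme $U_0$ is connected, and its finite \'etale covers extend functorially to open neighborhoods of $U_0$. The preimage of such a neighborhood contains every codimension one point of $Z'=Z\setminus\bigcup E_j$. By purity of the branch locus, we obtain a homomorphism $\pi_1(Z')\to\pi_1(U_0)$. It is compatible with the maps from $\pi^{-1}(U_0)$ to $Z'$ and to $U_0$. It induces $h\colon H^1(X)\to H^1(Z')$.

Consider the exact sequence
\[0\to H^1(Z)\to H^1(Z')\to\bigoplus_j\QQ_\ell\,E_j\xrightarrow{\ c_1\ }H^2(Z)\to H^2(Z').\]
We claim that $c_1$ is injective. An element of its kernel has degree zero on all curves in the closed fiber. These are linear conditions with integer coefficients. So a nonzero kernel would give a nonzero exceptional divisor that is numerically trivial over $B$. This contradicts the negativity lemma \cite[Lemma 1.17]{Kollar}, applied to the Stein factorization of $\pi$.

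Thus $h$ takes values in $H^1(Z)$. It agrees with $v^*$ on a dense open subset of the normal scheme $G_t$, hence on all of $G_t$.

With finite coefficients, the map $H^2(\pi_1(U_0))\to H^2(U_0)$ is injective. So if $\sum a_i\cup b_i$ vanishes on $U_0$, then $\sum h(a_i)\cup h(b_i)$ vanishes on $Z'$, and therefore lies in the image of $c_1$. This shows that $h$ is a framing. It also applies to $\eta_0$, because $L$ is trivial on $U_0$.
\end{proof}

Let $\xi\in\Spec B_0$ be the generic point of $\Sigma^h$.

\begin{lemma}\label{degree}
Some $E_j$ has image $T\subseteq\Spec B_0$ of dimension $s+1$ with $T\cap\V(f)=\Sigma^h$, such that $\theta^n$ has nonzero degree on the generic fiber of $E_j\to T$.
\end{lemma}

\begin{proof}
Localize at $\xi$, so that $Z$ has dimension $n+2$. For an $n$-cycle $\zeta$ on the fiber $Z_\xi$, write $\int_\zeta\theta^n$ for the degree of $\theta^n$ on $\zeta$ over the residue field. Each remaining $E_j$ is either \textit{vertical}, meaning contained in $Z_\xi$, or \textit{horizontal}. The image $T_j$ of a horizontal $E_j$ has dimension $s+1$, and it meets $\V(f)$ in $\Sigma^h$. Using intersection products of Cartier divisors \cite[Sections 2.4 and 20.1]{Fulton}, set
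\[\nu=\sum_ja_j\int_{E_j\cdot\dv(f)}\theta^n.\]
A vertical $E_j$ contributes zero, since $\dv(f)$ is principal. Degrees are constant in flat proper families over the normalization of $T_j$. So a horizontal $E_j$ contributes a multiple of the degree of $\theta^n$ on its generic fiber. It therefore suffices to show that $\nu\neq0$.

To compute $\nu$, expand $\dv(f)$ into its components. A vertical component $E_i$ contributes a multiple of $\int_{E_i}\theta^{n+1}$, by Lemma~\ref{extend}. This is zero, because $\eta_0^{n+1}\in\bigwedge^{2n+2}H=0$.

For the other components, the projection formula lets us compute on the $G_t$. The sections $w$ generate $v^*L$ and identify it with the ideal $(w)\mathcal O_{G_t}$. So $\theta=-c_1(\Xi)$ on $G_t$, where $\Xi=\V(w)$ is an effective Cartier divisor. Both $\Xi$ and $E_j|_{G_t}$ are supported over $\xi$. By symmetry of the intersection product,
\[\sum_ja_j\int_{E_j|_{G_t}}\theta^n=-\sum_ja_j\int_\Xi c_1(E_j)\,\theta^{n-1}=-\int_\Xi c_1(v^*L)^n.\]
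The last integral is a nonnegative integer, since $v^*L$ is globally generated. At least one $G_t$ is generically finite over $S^h$. For that one, the integral is the degree of $G_t\to S^h$ times the multiplicity of $(w)$ in $\mathcal O_{S^h,\xi}$, so it is positive. Hence $\nu$ is a negative integer.
\end{proof}

Assume for the next lemma that $\Lambda\neq k$. Let $\bar\xi$ be a geometric point over $\xi$, with values in a field $\Omega\supseteq\Kb$ embedded in $\CC$ over $\Qb$. The $\Lambda$-structure on $\Sigma$ gives a $W$-embedding
\[\sigma_{\bar\xi}\colon\Lambda\to\Kb,\qquad\varpi\mapsto z(\bar\xi).\]

\begin{lemma}\label{fiber}
Let $D_0$ be a connected smooth projective $\Omega$-variety mapping to $Z_{\bar\xi}$. There is an extension $\gamma\colon\Lambda'\to\Kb$ of $\sigma_{\bar\xi}$ such that $h\colon H\to H^1(D_0)$ preserves Hodge types when $H$ is identified with $H^1(A\otimes_\gamma\Omega)$.
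\end{lemma}

\begin{proof}
Pass to the strict henselization of $B_0$ at $\bar\xi$, and keep only the connected component of $Z$ that receives $D_0$.

Let $Z''\to Z$ be a connected finite \'etale cover. Its Stein factorization is an excellent normal local ring $B''$ of dimension $n+2\geq3$. By Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2}, the punctured spectrum of $B''/(f)$ is connected. Hence so is its preimage in $Z''$, and so is the closure $Z''\times_ZZ^\flat$ of that preimage. By proper base change, $Z^\flat_{\bar\xi}$ is connected and
\[H^1(Z_{\bar\xi})\to H^1(Z^\flat_{\bar\xi})\]
is injective. By connectedness, $v$ maps $Z^\flat_{\bar\xi}$ to a single fiber $A\otimes_\gamma\Omega$, and $\gamma$ extends $\sigma_{\bar\xi}$.

Choose a smooth projective $\Omega$-scheme $G$ surjecting onto the fiber of $\coprod G_t$ over $\bar\xi$. The kernel of $H^1(Z^\flat_{\bar\xi})\to H^1(G)$ is the part of weight zero \cite[8.2.5]{Deligne}. By strictness, the weight one quotient of $H^1(Z_{\bar\xi})$ embeds in $H^1(G)$ as a Hodge structure. On $G$ we have $h=v^*$, which preserves Hodge types. So the map from $H$ to this weight one quotient preserves Hodge types. The map to $H^1(D_0)$ factors through that quotient.
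\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Keep the assumption of \ref{setup}, and let $E_j\to T$ be as in Lemma~\ref{degree}. We claim that there is an integral closed subscheme $T'\subseteq T\times_W\Lambda$ of dimension $s+1$ such that
\begin{equation}\label{claim}
z=1\otimes\varpi\quad\text{on }(T'\cap\V(f))_{\mathrm{red}}.
\end{equation}

Suppose that $T$ has generic characteristic zero. Let $D$ be a resolution of a component of the geometric generic fiber of $E_j\to T$ on which $\theta^n$ has nonzero degree. Then Lemma~\ref{hodge} applies to $D$. If $\Lambda=k$, we conclude that $p=0$ on $T$, and $T'=T$ proves the claim.

Now let $\Lambda\neq k$. Then $\xi$ has characteristic zero, and hence so does $T$. Fix an irreducible component $\overline T$ of $T\times_W\Kb$. Take $D$ over its geometric generic point, and let $A'$, $u$ and $h'$ be given by Lemma~\ref{hodge}. We show that all generic points $\xi_1$ of $\overline T\cap\V(f)$ give the same embedding $\sigma\colon\Lambda\to\Kb$.

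Choose a finite extension of the function field of $\overline T$ over which $D$, the morphisms from $D$ to $Z$ and $A'$, and a point of $D$ are defined. Let $O$ be the strict henselization of a discrete valuation ring of this field centered at $\xi_1$. Let $\mathcal D$ be the normalization of the closure of the image of $D$ in $Z_O\times A'$. It is flat and projective over $O$, and it has a section.

For $a\in H$, the class $h(a)-u^*h'(a)\in H^1(\mathcal D)$ vanishes on the geometric generic fiber. On the generic fiber it therefore comes from $H^1(\operatorname{Frac}O)$. It is zero there, as one sees by restricting to the section. Since $\mathcal D$ is normal, we get $h|_H=u^*h'$ on $\mathcal D$.

By flatness, $\theta^n$ has nonzero degree on some component of the special fiber of $\mathcal D$. Let $D_0$ be a resolution of that component. Then $h\colon H\to H^1(D_0)$ is injective. The Hodge type of $h(H_\tau)$ on $D_0$ is that of $h'(H_\tau)$, which does not depend on $\xi_1$. By Lemma~\ref{fiber}, it is also the type of $H_\tau$ on $A\otimes_\gamma\Omega$. So the CM type $\gamma\Phi$ does not depend on $\xi_1$. By \eqref{reflex}, neither does $\sigma=\gamma|_\Lambda$.

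Let $T'$ be the closure of the image of $\overline T$ under the map $T\times_W\Kb\to T\times_W\Lambda$ defined by $\sigma$. Each component of $T'\cap\V(f)$ has dimension $s$. Its generic point therefore lies over $\xi$, and so it is the image of some $\xi_1$. This proves \eqref{claim}.

Finally, project $T'$ to $\Spec\Lambda[y,x]^h$. The fiber over the closed point lies in $\V(f)$, so it is a single point. Since the rings are henselian, the projection is finite. Its image has dimension $s+1$, and by \eqref{claim} it meets $\V(f)$ exactly in $\Sigma^h$. This contradicts Proposition~\ref{obstruction}.
\end{proof}

\section{Applications and examples}\label{S_examples}

In this section we prove Corollary~\ref{dichotomy} and examine the hypothesis on $R/pR$.

\begin{proof}[Proof of Corollary~\ref{dichotomy}]
If $R$ is unramified, it is a power series ring over $W$. Then $Q\to R$ has a section and $Q\cong R[[f]]$. So every $R[[x]]$-module $M$ lifts to $M[[f]]$, and (1) implies (2). If $R[[x]]/P$ lifts, then a prime of maximal dimension in the support of the lift shows that $P$ lifts up to support. So (2) implies (3). Finally, (3) implies (1) by Lemma~\ref{supports} and Theorem~\ref{main}.
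\end{proof}

\begin{example}
Theorem~\ref{main} applies to $W[[y_1,y_2]]/(p-y_1y_2)$, and to
\[W[[y_1,\dots,y_d]]/(p-y_1^{e_1}-\dots-y_d^{e_d})\]
whenever the $e_i\geq2$ are prime to $p$. It also applies to the ring of integers $V$ of any finite extension of $K$ other than $K$. So Hochster's lifts fail to exist over $V[[x]]$ in sufficiently many variables, although Serre's own proof of positivity covers these rings.
\end{example}

\begin{example}\label{positive}
Let $Q=W[[y,u]]$ and $f=y^p-p(1+u)$. The ring $R=Q/(f)$ is ramified, and $R/pR=k[[y,u]]/(y^p)$ is singular everywhere. We show that every prime of every $R[[x]]$ lifts up to support to $Q[[x]]$.

Put $Q_1=Q[t]/(t^p-f)$. This ring is finite over $Q$, and $Q_1/(t)=R$. Since $(y-t)^p\equiv y^p-f\equiv0$ modulo $p$, we can write
\[(y-t)^p=p(1+u_1)\qquad\text{with }u_1\in Q_1.\]
As $p$ is a nonzerodivisor on $R$, we have $u_1\equiv u$ modulo $t$. So $y\mapsto y-t$ and $u\mapsto u_1$ define a section of $Q_1\to R$, and $Q_1\cong R[[t]]$.

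For any $R[[x]]$-module $M$, the module $L=M[[t]]$ is finitely generated over $Q_1[[x]]$, hence over $Q[[x]]$. The element $f=t^p$ is a nonzerodivisor on $L$. Thus $L/fL$ is a liftable module with $\Supp L/fL=\Supp M$.
\end{example}

\appendix
\section{A local Lefschetz theorem}

In this section we record the form of the Lefschetz theorem used in Lemma~\ref{extend}. Results of this kind are due to Grothendieck and Raynaud \cite{SGA2,Raynaud}.

\begin{theorem}\label{lefschetz}
Let $B$ be a complete normal local domain, let $\ma$ be a proper ideal of height at least four, and let $0\neq f\in\ma$. Put $U=\Spec B\setminus\V(\ma)$ and $U_0=U\cap\V(f)$. Then $U_0$ is connected, and restriction is an equivalence from the colimit of the categories of finite \'etale covers of open neighborhoods of $U_0$ to the category of finite \'etale covers of $U_0$.
\end{theorem}

\begin{proof}
Let $\widehat U$ be the formal completion of $U$ along $U_0$. Let $M$ be a reflexive $B$-module. Then $H^0(U,M)=M$. By Grothendieck's finiteness theorem \cite[VIII, 2.3]{SGA2}, the module $H^1(U,M)=H^2_\ma(M)$ is finitely generated, so it is killed by a power of $f$. It follows that $H^0(\widehat U,\widehat M)=M$. Taking $M=B$ shows that $U_0$ is connected. Applying the equality to modules of homomorphisms gives full faithfulness.

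A finite \'etale cover of $U_0$ extends uniquely to a finite \'etale algebra $\mathcal F$ on $\widehat U$. We apply the proposition ``Algebraization in cohomological dimension 1'' of \cite[Algebraic and Formal Geometry]{Stacks}. It shows that the formal vector bundle $\mathcal F$ is the completion of a coherent sheaf on $U$, provided that
\[\depth(\widehat{\mathcal O}_{U,y})_{\mathfrak p}+\dim(\widehat{\mathcal O}_{U,y}/\mathfrak p)+\operatorname{dist}(y)>3\]
for all $y\in U_0$ and all primes $\mathfrak p$ of $\widehat{\mathcal O}_{U,y}$ not containing $f$. Here $\operatorname{dist}(y)$ is the distance from $y$ to $\V(\ma)$ defined there. It is at least $1$, and it is at least $\height\ma-\dim\mathcal O_{U,y}$.

The ring $\widehat{\mathcal O}_{U,y}$ is normal. If $\height\mathfrak p\leq2$, the first two terms add up to $\dim\mathcal O_{U,y}$. Otherwise they add up to at least $3$. So the inequality holds in both cases.

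Thus $\mathcal F=\widehat M$ for a $B$-module $M$, which we may replace by its double dual. By the first paragraph, the algebra structure of $\mathcal F$ comes from one on $M$. This algebra is \'etale at the points of $U_0$, and hence on a neighborhood of $U_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Artin} M.~Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES \textbf{36} (1969), 23--58.

\bibitem{Dao} H.~Dao, \emph{On liftable and weakly liftable modules}, J. Algebra \textbf{318} (2007), 723--736.

\bibitem{deJong} A.~J. de~Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem{Deligne} P.~Deligne, \emph{Th\'eorie de Hodge, III}, Publ. Math. IH\'ES \textbf{44} (1974), 5--77.

\bibitem{vDdB} R.~van Dobben de Bruyn, \emph{A variety that cannot be dominated by one that lifts}, Duke Math. J. \textbf{170} (2021), 1251--1289.

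\bibitem{Fulton} W.~Fulton, \emph{Intersection theory}, second ed., Springer, 1998.

\bibitem{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.

\bibitem{SGA7} A.~Grothendieck, P.~Deligne, and N.~Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7)}, Lecture Notes in Math. 288 and 340, Springer, 1972--1973.

\bibitem{Hartshorne} R.~Hartshorne, \emph{Topological conditions for smoothing algebraic singularities}, Topology \textbf{13} (1974), 241--253.

\bibitem{Hochster} M.~Hochster, \emph{An obstruction to lifting cyclic modules}, Pacific J. Math. \textbf{61} (1975), 457--463.

\bibitem{HZ} R.~Hu and S.~Zhang, \emph{Non-liftable varieties via \'etale cohomology rings}, arXiv:2607.18588.

\bibitem{ILO} L.~Illusie, Y.~Laszlo, and F.~Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque \textbf{363--364} (2014).

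\bibitem{KKMSW} B.~Katz, N.~KC, K.~Mohana Sundaram, A.~J. Soto Levins, and R.~Watson, \emph{Lifting systems for finite length modules}, arXiv:2602.01440.

\bibitem{KS} N.~KC and A.~J. Soto Levins, \emph{On liftings of modules of finite projective dimension}, Int. Math. Res. Not. IMRN (2024), no.~24, 14729--14736.

\bibitem{Kollar} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

\bibitem{Lau} E.~Lau, \emph{A classical proof of positivity of Serre's intersection numbers}, arXiv:2611.35847.

\bibitem{Ma} L.~Ma, \emph{A short proof of Serre positivity}, arXiv:2611.31796.

\bibitem{MumfordCM} D.~Mumford, \emph{A note of Shimura's paper ``Discontinuous groups and abelian varieties''}, Math. Ann. \textbf{181} (1969), 345--351.

\bibitem{MumfordAV} D.~Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

\bibitem{OpenAI} OpenAI, \emph{Positivity of Serre's intersection multiplicity}, preprint, 2026, \url{github.com/openai/math}.

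\bibitem{Raynaud} M.~Raynaud, \emph{Th\'eor\`emes de Lefschetz en cohomologie coh\'erente et en cohomologie \'etale}, M\'em. Soc. Math. France \textbf{41} (1975).

\bibitem{SerreTate} J.-P. Serre and J.~Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. (2) \textbf{88} (1968), 492--517.

\bibitem{ST} S.~R. Sinha and A.~Tripathi, \emph{Weak and Serre lifting of cyclic modules and the liftability of Auslander transposes}, arXiv:2609.37967.

\bibitem{Sommese} A.~J. Sommese, \emph{Non-smoothable varieties}, Comment. Math. Helv. \textbf{54} (1979), 140--146.

\bibitem{Stacks} The Stacks Project Authors, \emph{The Stacks project}, \url{https://stacks.math.columbia.edu}.

\end{thebibliography}
\end{document}
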